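\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Finite-energy flows at the Lions exponent]
{Finite-energy solutions to the Navier--Stokes equations at the Lions exponent and the sharp threshold for their uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak solutions with bounded kinetic energy to the incompressible Navier--Stokes equations with dissipation $(-\Delta)^\alpha$ on $\T^n$ and $\R^n$, $n\geq3$. On $\T^3$ they are known to be non-unique for $1\leq\alpha<5/4$. They are unique for $\alpha>5/4$, and the Lions exponent $\alpha=5/4$ has remained undecided. We prove that uniqueness fails at the Lions exponent $\alpha=(n+2)/4$ in every dimension $n\geq3$. There are arbitrarily small non-zero stationary solutions in $L^2$, smooth away from finitely many points, and every divergence-free datum in $L^2$ has a continuum of global solutions in $C([0,\infty);L^2)$. We also locate the exact threshold: for the dissipation $|D|^{(n+2)/2}g(|D|)$ with slowly varying $g$, uniqueness holds if and only if $\int_1^\infty r^{-1}g(r)^{-2}\,dr<\infty$.
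\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $\X$ be the torus $\T^n=(\R/2\pi\Z)^n$ or the whole space $\R^n$, with $n\geq3$. This paper concerns the system
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_tu+\LL u+\PP\div(u\otimes u)=0, & t>0,\ x\in\X,\\
\div u=0, & t\geq0,\ x\in\X,\\
u(0,x)=u_0(x), & x\in\X.
\end{cases}
\end{equation}
Here $u$ is the velocity, $\PP$ is the Helmholtz projection, and $\LL=m(|D|)$ is a non-negative Fourier multiplier. In the basic case $\LL=(-\Delta)^\alpha$, the system on $\R^n$ is invariant under
\[
u(t,x)\mapsto\lambda^{2\alpha-1}u(\lambda^{2\alpha}t,\lambda x),\qquad\lambda>0.
\]
This transformation preserves the kinetic energy exactly when $\alpha$ is the \emph{Lions exponent}
\[
\alpha_n:=\frac{n+2}{4}.
\]
Our aim is to decide whether a solution with bounded kinetic energy is determined by its initial datum at this exponent, when nothing is assumed about its dissipation. We show that it is not, and we find how much additional dissipation restores uniqueness.

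\subsection{Known results and the place of this work}
J.-L.~Lions \cite{Lio} proved that for $\alpha\geq\alpha_n$ each datum in $L^2$ has exactly one solution in $L^\infty_tL^2\cap L^2_tH^\alpha$. Tao \cite{Tao} and Barbato, Morandin, and Romito \cite{BMR} showed that smooth solutions remain global when the dissipation $(-\Delta)^{\alpha_n}$ is weakened by a logarithm.

The weak formulation makes sense for any $u\in L^\infty_tL^2$. In this larger class, Buckmaster and Vicol \cite{BV} proved non-uniqueness on $\T^3$ for $\alpha=1$. Luo and Titi \cite{LT} and Buckmaster, Colombo, and Vicol \cite{BCV} extended this to $1\leq\alpha<5/4$. For $\alpha>\alpha_n$, uniqueness in $L^\infty_tL^2$ is elementary; see Proposition \ref{prop:unique}. At and above $\alpha=5/4$, Li, Qu, Zeng, and Zhang \cite{LQZZ} obtained non-uniqueness in supercritical spaces, which do not control the energy uniformly in time. Cheskidov and Luo \cite{CL} did so in $C_tL^p$, $p<2$, for the classical equations on $\T^2$.

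Non-zero unforced stationary solutions give another source of non-uniqueness. For $\alpha=1$, such solutions were found in $L^2(\T^n)$ with $n\geq4$ by Luo \cite{Luo}, and in $L^2(\R^3)$ by Zhao \cite{Zha}. Lemari\'e-Rieusset \cite{LR} constructed rougher ones on $\T^2$. Fujii \cite{F2} constructed them in critical Besov spaces for $n\geq3$ and deduced non-uniqueness for the initial value problem. Cheskidov and Hou \cite{CH} obtained singular stationary solutions in Besov spaces of negative order and also treated arbitrary powers of the Laplacian.

To the best of our knowledge, neither the stationary nor the non-stationary problem has been settled in $L^2$ at $\alpha=\alpha_n$. The convex integration schemes of \cite{LT,BCV} use the gap $\alpha_n-\alpha>0$ to make the dissipative error small. On the other side, the proofs of unconditional uniqueness in $C_tL^n$ for $\alpha=1$ and $n\geq3$ \cite{FLT,LM} use a Sobolev embedding for $u\otimes u$. At the Lions exponent the corresponding embedding is $L^1\subset\dot H^{-n/2}$, which fails by a logarithm.

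Our starting point is the use that Fujii \cite{F1} made of this logarithm in the plane, where $\alpha_2=1$. He observed that the anisotropic Reynolds stress of an oscillating flow of amplitude $\delta$ contributes the same amount, of order $\delta^2$ in $L^2$, to every lower dyadic shell of the second iterate. Summed over about $\delta^{-2}$ shells, these contributions are of order one. He concluded that certain small forces admit no small time-periodic solution. We use the same accumulation to construct solutions. The flow created on each shell has an anisotropic Reynolds stress of its own, and we arrange that these stresses sustain the flow with no force at all.

\subsection{Main results}
Let $L^2_\sigma$ and $H^\infty_\sigma$ consist of the real divergence-free fields in $L^2(\X)$ and in $H^\infty=\bigcap_sH^s(\X)$, respectively. A \emph{weak solution} to \eqref{eq:NS} on $[0,T]$ is a weakly continuous map $u:[0,T]\to L^2_\sigma$ such that
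\begin{equation}\label{eq:weak}
(u(t),\varphi)=(u_0,\varphi)+\int_0^t\bigl\{(u\otimes u,\nabla\varphi)-(u,\LL\varphi)\bigr\}\,d\tau
\end{equation}
for all $t\in[0,T]$ and $\varphi\in H^\infty_\sigma$. Such a map is bounded in $L^2$. A \emph{stationary solution} is a weak solution that does not depend on $t$.

\subsubsection{The Lions exponent}
We begin with the stationary problem.

\begin{thm}[Stationary solutions of finite energy]\label{thm:1}
Let $n\geq3$, $\LL=(-\Delta)^{\alpha_n}$, and $\varepsilon>0$.
\begin{enumerate}
\item There is a stationary solution $U\in L^2_\sigma(\T^n)$ with mean zero and $0<\n{U}_{L^2}\leq\varepsilon$ whose singular support is $\{0\}$.
\item There is a stationary solution $U\in L^2_\sigma(\R^n)$ with $0<\n{U}_{L^2}\leq\varepsilon$ whose singular support is $\{\pm e_1,\dots,\pm e_n\}$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item The equation holds across the singular points; no force is concentrated there.
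\item For large $j$, the $j$th dyadic piece of the solution in (1) has $L^2$ norm comparable to $1/j$. Thus $U\in B^0_{2,q}$ for every $q>1$, but not for $q=1$. The latter is the Besov exponent for which unconditional uniqueness in the plane is proved in \cite{F1}.
\item A scalar precedent is the equation $-\Delta u=u^{n/(n-2)}$. It has distributional solutions that behave like $|x|^{2-n}|\log|x||^{-(n-2)/2}$ at the origin \cite{Avi}. Ni and Sacks \cite{NS} and Terraneo \cite{Ter} used such solutions to disprove uniqueness for the corresponding heat equation. There the nonlinearity has a sign. Here the role of that sign is played by the constant $\beta$ in \eqref{eq:beta}. It vanishes for $n=2$, and our results say nothing about that dimension.
\end{enumerate}
\end{rem}

The next theorem answers the question posed at the beginning.

\begin{thm}[Non-uniqueness for every datum]\label{thm:2}
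Let $n\geq3$, $\LL=(-\Delta)^{\alpha_n}$, and $u_0\in L^2_\sigma(\X)$. Then \eqref{eq:NS} has a family of global weak solutions
\[
\{u^y\}_{y\in\X}\subset C([0,\infty);L^2_\sigma(\X))
\]
such that, whenever $y\neq y'$, we have $u^y(t)\neq u^{y'}(t)$ for almost every $t>0$. If $\X=\T^n$ and $u_0$ has mean zero, then $u^y(t)$ converges exponentially in $L^2$ to $U(\cdot-y)$ as $t\to\infty$, where $U$ is a solution as in Theorem \ref{thm:1}\,(1).
\end{thm}

\begin{rem}
\begin{enumerate}
\item For almost every $t$, the field $u^y(t)$ is locally in $H^1$ away from $y$ and is not in $H^1$ near $y$. These solutions therefore lie outside the class of \cite{Lio}, and they are not Leray--Hopf solutions.
\item Combining Theorem \ref{thm:2} with \cite{BCV} and Proposition \ref{prop:unique}, we see that for $\alpha\geq1$ uniqueness in $C_tL^2(\T^3)$ holds if and only if $\alpha>5/4$.
\end{enumerate}
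\end{rem}

\subsubsection{The sharp threshold}
Non-uniqueness persists slightly above the Lions exponent. Consider $\LL=m(|D|)$ with
\begin{equation}\label{eq:m}
m(r)=r^{\frac n2+1}g(r),
\end{equation}
where $g\in C^\infty([0,\infty))$ is positive and satisfies
\begin{equation}\label{eq:g}
\lim_{r\to\infty}\frac{rg'(r)}{g(r)}=0,\qquad
\sup_{r\geq1}\frac{r^k|g^{(k)}(r)|}{g(r)}<\infty\quad(k=1,2,\dots).
\end{equation}
The choice $g\equiv1$ gives $(-\Delta)^{\alpha_n}$. Set
\[
I_g:=\int_1^\infty\frac{dr}{r\,g(r)^2}.
\]

\begin{thm}[Sharp threshold for uniqueness]\label{thm:3}
Let $n\geq3$ and assume \eqref{eq:m} and \eqref{eq:g}.
\begin{enumerate}
\item If $I_g<\infty$, then every $u_0\in L^2_\sigma(\X)$ has exactly one weak solution on each interval $[0,T]$, and every stationary solution on $\T^n$ is constant.
\item If $I_g=\infty$, then the conclusions of Theorem \ref{thm:1}\,(1) and Theorem \ref{thm:2} hold. When $\inf g=0$, the continuity of $u^y$ in time is asserted only in the weak topology of $L^2$.
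\end{enumerate}
\end{thm}

\begin{rem}
For $g(r)=\log^\theta(e+r)$, uniqueness holds if and only if $\theta>1/2$. In particular it fails for the logarithmically supercritical equations of \cite{Tao,BMR}, and also for the logarithmically subcritical equations with $0<\theta\leq1/2$.
\end{rem}

We now describe the proof, taking $g\equiv1$ for simplicity. Suppose that the Reynolds stress carried by the frequencies above $2^j$ is concentrated near the origin and has integral proportional to $a_j\,e_n\otimes e_n$, up to a multiple of the identity. As in \cite{F1}, it drives a flow on the $j$th shell whose $L^2$ norm is comparable to $a_j$, with no decay in $j$. By symmetry, the stress of this flow is again a multiple of $e_n\otimes e_n$ up to the identity, with coefficient close to $\beta a_j^2$. Consistency requires
\begin{equation}\label{eq:heur}
a_j-a_{j+1}\approx\beta a_j^2,\qquad a_j\to0 .
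\end{equation}
Since $\beta>0$ for $n\geq3$, we may take $a_j=(N+\beta j)^{-1}$ with $N$ large. The quadratic term is small on each shell, but it accumulates over about $1/a_j$ shells to the size of $a_j$ itself. The total energy is comparable to $\sum a_j^2$, which is of order $1/N$. For general $g$ we get $1/a_j=N+\beta\sum_{i<j}g(2^i)^{-2}$, and $a_j\to0$ exactly when $I_g=\infty$.

We turn \eqref{eq:heur} into an exact solution by a fixed point argument with pointwise bounds on the Fourier transform, a type of norm used in \cite{LS,CK}. On $\R^n$ the recursion would blow up at very low frequencies, which is the obstruction found in \cite{F1}. We remove it by placing $2n$ copies of the profile symmetrically, using a cancellation familiar from \cite{Bra}. Finally, we solve \eqref{eq:NS} around the stationary profile by the energy method, as is done for Landau solutions in \cite{KP}. Passing from a stationary solution to non-uniqueness by solving around it follows the strategy of \cite{F2}.

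\subsection{Organization and notation}
Section \ref{sec:pre} collects the linear tools. The stationary solutions are constructed in Section \ref{sec:stat}, and the initial value problem is treated in Section \ref{sec:evol}. Appendix \ref{sec:a} contains a convolution estimate used throughout.

We write $\jb{\xi}=(1+|\xi|^2)^{1/2}$ and $(\div F)_k=\sum_l\partial_lF_{kl}$. Matrices carry the Euclidean norm. The constants $C,c>0$ depend only on $n$, $g$, and fixed cut-off functions, unless stated otherwise. In particular, they do not depend on the large parameter $N$.

\section{Preliminaries}\label{sec:pre}
From now on we assume $n\geq3$, \eqref{eq:m}, and \eqref{eq:g}. Let $\mu$ be Lebesgue measure on $\R^n$ if $\X=\R^n$, and the counting measure of $\Z^n$, regarded as a measure on $\R^n$, if $\X=\T^n$. We set $\widehat u(\xi)=(2\pi)^{-n}\int_\X e^{-ix\cdot\xi}u\,dx$, so that in both cases
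\[
\widehat{uv}(\xi)=\int\widehat u(\xi-\eta)\widehat v(\eta)\,d\mu(\eta),\qquad
\n{u}_{L^2}^2=(2\pi)^n\int|\widehat u|^2\,d\mu .
\]
We abbreviate $g(|\xi|)$ and $m(|\xi|)$ to $g(\xi)$ and $m(\xi)$. The symbol of $\PP$ is $P(\xi)=I-|\xi|^{-2}\xi\otimes\xi$ for $\xi\neq0$.

By \eqref{eq:g}, for each $\theta>0$ the function $p=g$ satisfies
\begin{equation}\label{eq:slow}
p(\xi)\leq C_0\,p(\eta)\max\Bigl\{\frac{\jb\xi}{\jb\eta},\frac{\jb\eta}{\jb\xi}\Bigr\}^{\theta}\qquad(\xi,\eta\in\R^n)
\end{equation}
with $C_0=C_0(g,\theta)$. A positive measurable function $p$ is called \emph{slow} if \eqref{eq:slow} holds with $\theta=1/16$. All powers of $g$ are slow.

Let $Y$ be the space with norm $\n{w}_Y^2=\n{w}_{L^2}^2+\|\LL^{1/2}w\|_{L^2}^2$. Since $1+m(\xi)$ is comparable to $\jb\xi^{2\alpha_n}g(\xi)$ and $\alpha_n\geq5/4$, we have $Y\subset H^1$.

\begin{lemm}\label{lemm:tri}
If $V\in L^2$ and $|\widehat V(\xi)|\leq\varepsilon g(\xi)\jb\xi^{-n/2}$, then
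\[
|(V\otimes w+w\otimes V,\nabla\varphi)|\leq C\varepsilon\n{w}_Y\n{\varphi}_Y
\qquad(w\in Y,\ \varphi\in H^\infty).
\]
\end{lemm}
\begin{proof}
By the Plancherel theorem, it suffices to show that the kernel
\[
k(\xi,\eta)=\frac{g(\xi-\eta)}{\jb{\xi-\eta}^{n/2}}\cdot
\frac{\jb\xi^{1-\alpha_n}}{g(\xi)^{1/2}}\cdot\frac{\jb\eta^{-\alpha_n}}{g(\eta)^{1/2}}
\]
defines a bounded operator on $L^2(\mu)$. Let $h(\xi)=\jb\xi^{-n/2}$. We apply Lemma \ref{lemm:conv} with $s_1=n/2$, first for $s_2=n/2+\alpha_n$ and then for $s_2=n/2+\alpha_n-1$. Both choices are admissible because $n\geq3$. As $2\alpha_n-1=n/2$, we obtain
\[
\int k(\xi,\eta)h(\eta)\,d\mu(\eta)\leq Ch(\xi),\qquad
\int k(\xi,\eta)h(\xi)\,d\mu(\xi)\leq Ch(\eta).
\]
The Schur test gives the claim.
\end{proof}

Fix a smooth radial function $\phi$ with $0\leq\phi\leq1$, $\phi=0$ for $|\xi|\leq1/2$, and $\phi=1$ for $|\xi|\geq1$. Define a linear map from matrices to vectors by
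\begin{equation}\label{eq:M}
M(\xi)S:=\frac{\phi(\xi)}{m(\xi)}P(\xi)S\xi,
\end{equation}
with $M(\xi)=0$ for $|\xi|\leq1/2$. Then $M(\xi)I=0$, and \eqref{eq:g} gives
\begin{equation}\label{eq:Mest}
|\nabla^kM(\xi)|\leq C_k\,g(\xi)^{-1}\jb\xi^{-\frac n2-k}\qquad(k=0,1,2,\dots).
\end{equation}

\begin{lemm}\label{lemm:reg}
Let $U\in L^2$ satisfy $\widehat U=-iM\,\widehat{U\otimes U}$ for $|\xi|\geq1$. If $U\in H^{1/2}_{\rm loc}(\Omega)$ for an open set $\Omega\subset\X$, then $U\in C^\infty(\Omega)$.
\end{lemm}
\begin{proof}
Suppose that $U\in H^s_{\rm loc}(\Omega)$ with $s\geq1/2$. The product of two $H^s$ functions lies in $H^{2s-n/2}$ if $s<n/2$, in $H^{s'}$ for all $s'<n/2$ if $s=n/2$, and in $H^s$ if $s>n/2$; see \cite[Chapter 2]{BCD}. In each case $U\otimes U\in H^{s-n/2+1/4}_{\rm loc}(\Omega)$. By \eqref{eq:Mest}, the multiplier $M(D)$ is a pseudodifferential operator with symbol in $S^{-n/2+1/16}_{1,0}$, so it is pseudolocal and gains $n/2-1/16$ derivatives. Moreover, $U+iM(D)(U\otimes U)$ is smooth, because its Fourier transform has compact support. Hence $U\in H^{s+1/8}_{\rm loc}(\Omega)$, and we iterate.
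\end{proof}

\section{Stationary analysis: Proof of Theorem \ref{thm:1}}\label{sec:stat}
Throughout this section we assume $I_g=\infty$.

\subsection{Construction of the singular profile}
Let $D_0=\{|\xi|<2\}$ and $D_j=\{2^j\leq|\xi|<2^{j+1}\}$ for $j\geq1$. For $N\geq1$ and $j\geq0$ we set
\begin{equation}\label{eq:beta}
\beta:=\frac{n-2}{n(n+4)}|\mathbb S^{n-1}|\log2,\qquad
\gamma_j:=\frac{\beta}{g(2^j)^2},\qquad
a_j:=\Bigl(N+\sum_{i<j}\gamma_i\Bigr)^{-1},
\end{equation}
and $\delta_N:=\sup_j\gamma_ja_j$. The assumption $I_g=\infty$ means that $\sum\gamma_j=\infty$, that is, $a_j\to0$. By \eqref{eq:g} we have $\gamma_{j+1}/\gamma_j\to1$. Hence $\gamma_j/\sum_{i<j}\gamma_i\to0$, and therefore
\[
\delta_N\to0\qquad(N\to\infty).
\]
We always take $N$ so large that $\delta_N\leq1/100$. Then
\begin{equation}\label{eq:a}
1\leq\frac{a_j}{a_{j+1}}\leq1+\delta_N\leq2^{1/32},\qquad
\sum_j\gamma_ja_j^2\leq2\sum_j(a_j-a_{j+1})=\frac2N .
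\end{equation}
Define $\rho(\xi):=\gamma_j^{1/2}a_j$ for $\xi\in D_j$. By \eqref{eq:a}, and by \eqref{eq:slow} for $g$ with $\theta=1/32$, the function $\rho$ is slow with a constant independent of $N$. Furthermore,
\begin{equation}\label{eq:rho}
\rho(\xi)\leq C\delta_Ng(\xi),\qquad\int\rho(\xi)^2\jb\xi^{-n}\,d\mu\leq\frac CN .
\end{equation}

Let $G$ be the group of signed permutation matrices $O$ with $Oe_n=\pm e_n$. It contains $-I$ and preserves $\mu$. A vector field $v$ is \emph{$G$-equivariant} if $v(O\xi)=Ov(\xi)$ for all $O\in G$. A matrix field $\Sigma$ is $G$-equivariant if $\Sigma(O\xi)=O\Sigma(\xi)O^{\rm t}$. Finally, let $\chi_k(x)=e^{ix_k}-1$ on $\T^n$ and $\chi_k(x)=x_k$ on $\R^n$.

\begin{prop}\label{prop:V}
For all sufficiently large $N$, there is a $G$-equivariant field $V\in L^2_\sigma(\X)$ such that
\begin{gather}
\widehat V=-iM\,\widehat{V\otimes V},\label{eq:V1}\\
|\widehat V(\xi)|\leq C\delta_Ng(\xi)\jb\xi^{-n/2},\qquad
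\n{V}_{L^2}+\sum_{k=1}^n\n{\chi_kV}_{H^1}\leq CN^{-1/2},\label{eq:V2}\\
c\gamma_ja_j^2\leq\int_{D_j}|\widehat V|^2\,d\mu\leq C\gamma_ja_j^2\qquad\text{for all large }j.\label{eq:V3}
\end{gather}
\end{prop}

\begin{rem}\label{rem:V}
We record two consequences.
\begin{enumerate}
\item By \eqref{eq:V1}, the distribution $f:=\LL V+\PP\div(V\otimes V)$ has Fourier transform $i(1-\phi)P\,\widehat{V\otimes V}\,\xi$. Thus $f=0$ on $\T^n$, and $f\in L^2$ on $\R^n$.
\item Since $\rho$ is slow, \eqref{eq:V3} shows that $V\notin H^{1/2}$. By \eqref{eq:V2}, $V$ belongs to $H^1$ outside any neighborhood of the origin. Hence $V$ is not in $H^{1/2}$ on any neighborhood of the origin.
\end{enumerate}
\end{rem}

We look for $V$ in the form $\widehat V=-iM\Sigma$ with a real matrix field $\Sigma$. Then \eqref{eq:V1} holds if $\Sigma$ equals $\widehat{V\otimes V}$ up to a multiple of $I$. Direct iteration of this relation is unstable, since it doubles relative errors in the amplitude. We therefore treat the amplitudes on the shells as separate unknowns and update their reciprocals.

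Put $E:=e_n\otimes e_n$. For a matrix $S$, let
\[
S':=\frac1{n-1}\sum_{k<n}S_{kk},\qquad \Pi S:=S-S'I,\qquad \ell(S):=S_{nn}-S'.
\]
The map $\Pi$ commutes with conjugation by $G$, and $M\Pi S=MS$. A matrix $S$ that commutes with $G$ is diagonal with its first $n-1$ entries equal, so that
\begin{equation}\label{eq:inv}
\Pi S=\ell(S)E .
\end{equation}
The first lemma computes the anisotropic stress produced by one shell.

\begin{lemm}\label{lemm:beta}
The numbers $\beta_j:=\int_{D_j}\ell(ME\otimes ME)\,d\mu$ satisfy $|\beta_j|\leq C\gamma_j$ and $\beta_j/\gamma_j\to1$.
\end{lemm}
\begin{proof}
The bound follows from \eqref{eq:Mest}. For $|\xi|\geq1$ and $\omega=\xi/|\xi|$, we have
\[
M(\xi)E=\frac{\Theta(\omega)}{|\xi|^{n/2}g(\xi)},\qquad\Theta(\omega):=\omega_n(e_n-\omega_n\omega),
\]
and
\[
\ell(\Theta\otimes\Theta)=\omega_n^2(1-\omega_n^2)^2-\frac{\omega_n^4(1-\omega_n^2)}{n-1}.
\]
The averages of $\omega_n^2$, $\omega_n^4$, and $\omega_n^6$ over $\mathbb S^{n-1}$ are
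\[
\frac1n,\qquad\frac3{n(n+2)},\qquad\frac{15}{n(n+2)(n+4)}.
\]
Hence the average of $\ell(\Theta\otimes\Theta)$ is
\[
\frac{(n^2-1)-3}{n(n+2)(n+4)}=\frac{n-2}{n(n+4)},
\]
and the Lebesgue integral of $|\xi|^{-n}\ell(\Theta\otimes\Theta)$ over $D_j$ equals $\beta$ for $j\geq1$. On the lattice, the corresponding sum is a Riemann sum for the integral over $\{1\leq|\xi|<2\}$ with mesh $2^{-j}$, so it tends to $\beta$. Finally, \eqref{eq:g} shows that $g(\xi)/g(2^j)\to1$ uniformly for $\xi\in D_j$.
\end{proof}

The second lemma says that the nonlinear term on a given shell is, to leading order, the sum of the stresses of all higher shells.

\begin{lemm}\label{lemm:Q}
Let $\Sigma:\R^n\to\R^{n\times n}$ be $G$-equivariant and locally Lipschitz, with $|\Sigma|\leq3a_j$ and $|\nabla\Sigma|\leq2^{-j}a_j$ almost everywhere on each $D_j$. Set $v=M\Sigma$ and, for $\xi\in\R^n$ and $j\geq0$,
\[
Q(\xi):=\int v(\eta-\xi)\otimes v(\eta)\,d\mu(\eta),\quad
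q_j:=\int_{D_j}\ell(v\otimes v)\,d\mu,\quad
\tau_j:=\sum_{i\geq j}q_i .
\]
Then $Q$ is $G$-equivariant and locally Lipschitz, and
\begin{equation}\label{eq:Q}
|q_j|+|\Pi Q-\tau_jE|+2^j|\nabla Q|\leq C\gamma_ja_j^2\qquad\text{a.e. on }D_j .
\end{equation}
\end{lemm}
\begin{proof}
The field $v$ is $G$-equivariant, and \eqref{eq:Mest} gives
\begin{equation}\label{eq:v}
|v(\xi)|+\jb\xi|\nabla v(\xi)|\leq C\rho(\xi)\jb\xi^{-n/2}.
\end{equation}
This yields the bound for $q_j$. For $\xi$ in a bounded set, the integrand of $Q$ is dominated by a multiple of $\rho(\eta)^2\jb\eta^{-n}$, which is integrable by \eqref{eq:rho}. Hence $Q$ is continuous, and it is $G$-equivariant because $\mu$ is $G$-invariant.

We differentiate $Q$ under the integral sign in the sense of distributions and apply Lemma \ref{lemm:conv} with $(s_1,s_2)=(n/2+1,n/2)$. This gives $|\nabla Q(\xi)|\leq C\rho(\xi)^2\jb\xi^{-1}$.

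For $\xi\in D_j$, write
\begin{align*}
Q(\xi)-\int_{|\eta|\geq2^{j+2}}v\otimes v\,d\mu
={}&\int_{|\eta|<2^{j+2}}v(\eta-\xi)\otimes v(\eta)\,d\mu(\eta)\\
&+\int_{|\eta|\geq2^{j+2}}\bigl(v(\eta-\xi)-v(\eta)\bigr)\otimes v(\eta)\,d\mu(\eta).
\end{align*}
In the first integral on the right we have $1\leq C\jb\xi/\jb\eta$. In the second we have $|\xi|\leq|\eta|/2$, so \eqref{eq:v} implies
\[
|v(\eta-\xi)-v(\eta)|\leq C\frac{\jb\xi}{\jb\eta}\,\rho(\eta-\xi)\jb{\eta-\xi}^{-n/2}.
\]
By Lemma \ref{lemm:conv}, both integrals are bounded by
\[
C\jb\xi\int\frac{\rho(\xi-\eta)}{\jb{\xi-\eta}^{n/2}}\,\frac{\rho(\eta)}{\jb\eta^{n/2+1}}\,d\mu(\eta)\leq C\rho(\xi)^2=C\gamma_ja_j^2 .
\]
The matrix $\int_{|\eta|\geq2^{j+2}}v\otimes v\,d\mu$ commutes with $G$, so $\Pi$ maps it to $\tau_{j+2}E$ by \eqref{eq:inv}. Since $|\tau_j-\tau_{j+2}|\leq C\gamma_ja_j^2$, we obtain \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:V}]
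\emph{Step 1: the convex set.}
Let $0<\kappa\leq1$ be a constant, to be fixed before $N$. Let $\mathcal S$ be the set of pairs $(b,\Sigma)$, where $b=(b_j)_{j\geq0}$ is a real sequence and $\Sigma:\R^n\to\R^{n\times n}$ is $G$-equivariant and locally Lipschitz, such that for all $j$
\begin{equation}\label{eq:S}
\frac{a_j}2\leq b_j\leq2a_j,\qquad
|\Sigma-b_jE|\leq\kappa a_j\ \text{ and }\ |\nabla\Sigma|\leq2^{-j}a_j\ \text{ a.e. on }D_j .
\end{equation}
We use termwise convergence for $b$ and locally uniform convergence for $\Sigma$. By the Arzel\`a--Ascoli theorem, $\mathcal S$ is a compact convex subset of a Fr\'echet space.

For a sequence $z$, let $\mathcal I[z]$ be the continuous radial function that is affine in $|\xi|$ on each $D_j$, equals $z_0$ at the origin, and equals $z_j$ on $|\xi|=2^j$ for $j\geq1$. On $D_j$ it satisfies
\begin{equation}\label{eq:I}
|\mathcal I[z]-z_j|\leq|z_{j+1}-z_j|,\qquad|\nabla\mathcal I[z]|\leq2^{-j}|z_{j+1}-z_j| .
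\end{equation}
Since $a_j-a_{j+1}\leq\delta_Na_j$, the pair $(a,\mathcal I[a]E)$ belongs to $\mathcal S$ once $\delta_N\leq\kappa$.

\emph{Step 2: the amplitudes.}
Let $(b,\Sigma)\in\mathcal S$, and let $v,Q,q_j,\tau_j$ be as in Lemma \ref{lemm:Q}. Set
\[
\nu_j:=\frac{q_j}{b_jb_{j+1}} .
\]
On $D_j$ we have $v=b_jME+M(\Sigma-b_jE)$, and $\int_{D_j}|M|^2d\mu\leq C\gamma_j$. Therefore $|q_j-b_j^2\beta_j|\leq C\kappa\gamma_ja_j^2$. The continuity of $\Sigma$ across $|\xi|=2^{j+1}$ gives $|b_j-b_{j+1}|\leq2\kappa a_j$. Together with $b_j,b_{j+1}\geq a_j/4$, these bounds yield
\[
|\nu_j-\beta_j|\leq C_1\kappa\gamma_j,
\]
where $C_1\geq1$ is independent of $\kappa$ and $N$. We fix $\kappa=1/(8C_1)$. By Lemma \ref{lemm:beta}, there is $j_0$, independent of $N$ and of $(b,\Sigma)$, such that
\begin{equation}\label{eq:nu}
|\nu_j|\leq C\gamma_j\quad(j\geq0),\qquad|\nu_j-\gamma_j|\leq\frac{\gamma_j}4\quad(j\geq j_0).
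\end{equation}
Consequently, for large $N$ and all $j$,
\[
\Bigl|\sum_{i<j}(\nu_i-\gamma_i)\Bigr|\leq C+\frac14\sum_{i<j}\gamma_i\leq\frac1{2a_j}.
\]
We may thus define
\[
\widetilde b_j:=\Bigl(N+\sum_{i<j}\nu_i\Bigr)^{-1},
\]
and we have
\begin{equation}\label{eq:btilde}
\frac23a_j\leq\widetilde b_j\leq2a_j,\qquad
|\widetilde b_j-\widetilde b_{j+1}|=|\nu_j|\widetilde b_j\widetilde b_{j+1}\leq C\gamma_ja_j^2 .
\end{equation}

\emph{Step 3: the fixed point.}
Define
\[
\widetilde\Sigma:=\Pi Q+\mathcal I[\widetilde b-\tau]E .
\]
This field is $G$-equivariant and locally Lipschitz. From \eqref{eq:Q}, \eqref{eq:I}, and \eqref{eq:btilde}, we get
\[
|\widetilde\Sigma-\widetilde b_jE|+2^j|\nabla\widetilde\Sigma|\leq C\gamma_ja_j^2\leq C\delta_Na_j\qquad\text{a.e. on }D_j .
\]
If $N$ is so large that $C\delta_N\leq\kappa$, then $(b,\Sigma)\mapsto(\widetilde b,\widetilde\Sigma)$ maps $\mathcal S$ into itself.

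This map is continuous. Indeed, the bound \eqref{eq:v} is uniform on $\mathcal S$, so $q_j$, $\tau_j$, and $Q(\xi)$ depend continuously on $\Sigma$ by dominated convergence. The Lipschitz bound in \eqref{eq:S} then turns pointwise convergence of $\widetilde\Sigma$ into locally uniform convergence. By the Schauder--Tychonoff theorem, there is a fixed point $(b,\Sigma)\in\mathcal S$.

At the fixed point, $1/b_{j+1}-1/b_j=\nu_j$, which means that $b_j-b_{j+1}=q_j$. Now $b_j\leq2a_j\to0$; this is where $I_g=\infty$ is used. Summing in $j$, we obtain $b=\tau$. Hence
\[
\Sigma=\Pi Q,\qquad v=MQ .
\]

\emph{Step 4: conclusion.}
Define $V$ by $\widehat V=-iv$. The field $v$ is real, orthogonal to $\xi$, and odd, since $-I\in G$. Thus $V$ is real, divergence-free, and $G$-equivariant. Also,
\[
\widehat{V\otimes V}(\xi)=-\int v(\xi-\eta)\otimes v(\eta)\,d\mu(\eta)=Q(\xi),
\]
which proves \eqref{eq:V1}. The Fourier transform of $\chi_kV$ is $-i(v(\xi-e_k)-v(\xi))$ on $\T^n$ and $\partial_kv(\xi)$ on $\R^n$. Hence \eqref{eq:V2} and the upper bound in \eqref{eq:V3} follow from \eqref{eq:v} and \eqref{eq:rho}. For $j\geq j_0$, \eqref{eq:nu} gives
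\[
\int_{D_j}|v|^2\,d\mu\geq q_j=\nu_jb_jb_{j+1}\geq c\gamma_ja_j^2,
\]
which is the lower bound in \eqref{eq:V3}.
\end{proof}

\subsection{Cancellation of the low frequencies on the whole space}
In this subsection, $\X=\R^n$ and $g\equiv1$. Let $\mathcal B:=-\LL^{-1}\PP\div$. Its symbol is homogeneous of degree $-n/2$ and smooth away from the origin. Hence $\mathcal BF=K*F$ for $F\in L^1$, where
\[
|K(x)|+|x||\nabla K(x)|\leq C|x|^{-n/2},\qquad K(x)I=0 .
\]
Let $p=2n/(n-1)$ and $q=2n/(2n-1)$, so that $1/q=1/2+1/p$ and $\dot H^{1/2}\subset L^p$. We use the norms
\[
\n{w}_X:=\n{w}_{\dot H^{1/2}}+\|\jb x^{1/2}w\|_{L^2},\qquad
\n{F}_Z:=\|\jb xF\|_{L^1}+\|\jb x^{1/2}F\|_{L^q}.
\]
The H\"older inequality gives
\begin{equation}\label{eq:prod}
\n{h\otimes w}_Z+\n{w\otimes h}_Z\leq C\|\jb x^{1/2}h\|_{L^2}\n{w}_X .
\end{equation}

\begin{lemm}\label{lemm:B}
If $F\in Z$ and $\int F\,dx$ is a multiple of $I$, then $\n{\mathcal BF}_X\leq C\n{F}_Z$.
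\end{lemm}
\begin{proof}
The $\dot H^{1/2}$ bound follows from the Sobolev embedding $L^q\subset\dot H^{-(n-1)/2}$. For the weighted bound, split $K=K_0+K_\infty$ with $K_\infty(x)=\phi(x)K(x)$. The kernel $K_0$ has compact support and belongs to $L^r$ for $1/r=1/2+1/(2n)$. The Young inequality therefore gives
\[
\|\jb x^{1/2}K_0*F\|_{L^2}\leq C\|\jb x^{1/2}F\|_{L^q}.
\]
Since $K_\infty(x)I=0$, we have
\[
K_\infty*F(x)=\int\bigl(K_\infty(x-y)-K_\infty(x)\bigr)F(y)\,dy .
\]
For $|x|\geq2\jb y$, the difference of the kernels is at most $C|y|\jb x^{-n/2-1}$. For $|x|<2\jb y$, it is at most $C\jb{x-y}^{-n/2}+C\jb x^{-n/2}$. Thus
\[
\bigl\|\jb x^{1/2}(K_\infty(x-y)-K_\infty(x))\bigr\|_{L^2_x}\leq C\jb y^{1/2}\log^{1/2}(2+|y|)\leq C\jb y,
\]
and the Minkowski inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
\begin{proof}[Proof of Theorem \ref{thm:1}]
(1) Take $U=V$ from Proposition \ref{prop:V} with $N$ large. It has mean zero and norm at most $CN^{-1/2}$. By Remark \ref{rem:V}, it is a stationary solution, it is singular at the origin, and it is locally in $H^1$ elsewhere. By Lemma \ref{lemm:reg}, it is smooth on $\T^n\setminus\{0\}$. This argument applies to every $g$ with $I_g=\infty$.

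(2) Let $H$ be the group of all signed permutation matrices, and let $\mathcal P=\{\pm e_1,\dots,\pm e_n\}$. For $z\in\mathcal P$, choose $O\in H$ with $Oe_n=z$ and set
\[
V_z(x):=OV(O^{-1}(x-z)),\qquad W:=\sum_{z\in\mathcal P}V_z .
\]
Since $V$ is $G$-equivariant, $V_z$ does not depend on the choice of $O$, and $W$ is $H$-equivariant. By \eqref{eq:V1}, $V_z=\mathcal B\phi(D)(V_z\otimes V_z)$. Hence $U=W+w$ satisfies $U=\mathcal B(U\otimes U)$ if
\begin{equation}\label{eq:w}
w=\mathcal B\bigl(F_0+W\otimes w+w\otimes W+w\otimes w\bigr),
\end{equation}
where
\[
F_0:=\sum_z(1-\phi(D))(V_z\otimes V_z)+\sum_{z\neq z'}V_z\otimes V_{z'} .
\]
From \eqref{eq:V2} and $H^1\subset L^p$, we obtain
\[
\|\jb xV_z\|_{L^2}+\n{V_z}_{L^p(|x-z|>1/2)}\leq CN^{-1/2}.
\]
The operator $1-\phi(D)$ is convolution with a Schwartz function. Moreover, if $z\neq z'$, then every $x$ is at distance more than $1/2$ from at least one of $z$ and $z'$. It follows that $\n{F_0}_Z\leq C/N$.

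If $w$ is $H$-equivariant, then so is the matrix field in \eqref{eq:w}. Its integral commutes with $H$ and is therefore a multiple of $I$. By Lemma \ref{lemm:B} and \eqref{eq:prod}, the right-hand side of \eqref{eq:w} has $X$ norm at most
\[
C\bigl(N^{-1}+N^{-1/2}\n{w}_X+\n{w}_X^2\bigr).
\]
On the ball of radius $2C/N$ in the space of real $H$-equivariant fields in $X$, its Lipschitz constant is $O(N^{-1/2})$. For large $N$, the contraction principle gives a solution $w$ in this ball.

Then $U=W+w\in L^2_\sigma$ is a stationary solution with $\n{U}_{L^2}\leq CN^{-1/2}$. Since $w\in H^{1/2}$, Remark \ref{rem:V} shows that $U$ is locally in $H^{1/2}$ outside $\mathcal P$ and is not in $H^{1/2}$ near any point of $\mathcal P$. By Lemma \ref{lemm:reg}, its singular support is $\mathcal P$.
\end{proof}

\section{Non-stationary analysis: Proofs of Theorems \ref{thm:2} and \ref{thm:3}}\label{sec:evol}
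Let $J_R$ denote the sharp Fourier projection onto $\{|\xi|\leq R\}$.

\subsection{Global solutions around the singular profile}
\begin{prop}\label{prop:evol}
There is $\varepsilon_1=\varepsilon_1(n,g)>0$ with the following property. Let $V\in L^2_\sigma$ satisfy
\[
|\widehat V(\xi)|\leq\varepsilon_1g(\xi)\jb\xi^{-n/2},\qquad f:=\LL V+\PP\div(V\otimes V)\in L^2 .
\]
Then for every $u_0\in L^2_\sigma$, there is a global weak solution $u=V+w$ to \eqref{eq:NS} with $w\in L^2(0,T;Y)$ for all $T>0$. Moreover:
\begin{enumerate}
\item If $\inf g>0$, then $u\in C([0,\infty);L^2)$.
\item If $\X=\T^n$, $f=0$, and $u_0-V$ has mean zero, then
$\n{w(t)}_{L^2}\leq e^{-ct}\n{u_0-V}_{L^2}$.
\item If $V=0$, then $\n{u(t)}_{L^2}^2+2\int_0^t\|\LL^{1/2}u\|_{L^2}^2\,d\tau\leq\n{u_0}_{L^2}^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the following ordinary differential equation in $J_RL^2_\sigma$:
\[
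\partial_tw_R+\LL w_R+J_R\PP\div(w_R\otimes w_R+V\otimes w_R+w_R\otimes V)=-J_Rf,
\]
with $w_R(0)=J_R(u_0-V)$. Its vector field is locally Lipschitz, because $J_R\PP\div$ maps $L^1$ boundedly into $L^2$. We test the equation with $w_R$. The cubic term vanishes, and Lemma \ref{lemm:tri} gives
\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\n{w_R}_{L^2}^2+\|\LL^{1/2}w_R\|_{L^2}^2\leq C\varepsilon_1\n{w_R}_Y^2+\n{f}_{L^2}\n{w_R}_{L^2}.
\end{equation}
If $C\varepsilon_1\leq1/2$, the Gronwall inequality shows that $w_R$ is global and is bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;Y)$, uniformly in $R$. The equation then bounds $\partial_tw_R$ in $L^\infty(0,T;H^{-n-2})$.

Since $Y\subset H^1$, the Aubin--Lions lemma and the Arzel\`a--Ascoli theorem give a subsequence and a weakly continuous limit $w$ such that $w_R\to w$ strongly in $L^2(0,T;L^2_{\rm loc})$, weakly in $L^2(0,T;Y)$, and weakly in $L^2$ at each time, for all $T$. For $\varphi\in H^\infty_\sigma$, the fields $\nabla J_R\varphi$ converge uniformly to $\nabla\varphi$, which tends to zero at infinity when $\X=\R^n$. We may therefore pass to the limit in all terms. Adding the equation for $V$, we see that $u=V+w$ satisfies \eqref{eq:weak}.

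For (1), we have $Y\subset H^{\alpha_n}$. Let $1/p_1=1/2-\alpha_n/n$ and $1/p_2=1/2-(\alpha_n-1)/n$. These numbers are positive because $n\geq3$, and their sum is $1/2$. The Sobolev embedding gives
\[
|(w\otimes w,\nabla\varphi)|\leq\n{w}_{L^2}\n{w}_{L^{p_1}}\n{\nabla\varphi}_{L^{p_2}}\leq C\n{w}_{L^2}\n{w}_Y\n{\varphi}_Y .
\]
Together with Lemma \ref{lemm:tri}, this shows that $\partial_tw\in L^2(0,T;Y_\sigma^*)$, where $Y_\sigma=Y\cap L^2_\sigma$. A function in $L^2(0,T;Y_\sigma)$ whose derivative lies in $L^2(0,T;Y_\sigma^*)$ is continuous with values in $L^2$; see \cite[Chapter III, Lemma 1.2]{Tem}.

For (2), the field $w_R$ has mean zero, so $\n{w_R}_Y\leq C\|\LL^{1/2}w_R\|_{L^2}$. If $\varepsilon_1$ is small, \eqref{eq:energy} gives exponential decay uniformly in $R$. For (3), the right-hand side of \eqref{eq:energy} can be replaced by zero. Both estimates pass to the weak limit.
\end{proof}

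\subsection{Unconditional uniqueness above the threshold}
The next statement does not use \eqref{eq:m} or \eqref{eq:g}. In particular, it covers $(-\Delta)^\alpha$ with $\alpha>\alpha_n$.

\begin{prop}\label{prop:unique}
Let $m\geq0$ be a continuous radial symbol of polynomial growth such that
\begin{equation}\label{eq:int}
\int|\xi|^2\min\{1,m(\xi)^{-2}\}\,d\mu<\infty .
\end{equation}
Then two weak solutions to \eqref{eq:NS} on $[0,T]$ with the same initial datum coincide.
\end{prop}
\begin{proof}
Let $u_1,u_2$ be two such solutions, with $L^2$ norms bounded by $A$. Put $w=u_1-u_2$ and $F=u_1\otimes w+w\otimes u_2$. Testing \eqref{eq:weak} with $J_R\varphi$ gives a linear ordinary differential equation for $J_Rw$. Solving it for every $R$, we find
\[
\widehat w(t,\xi)=-i\int_0^te^{-(t-\tau)m(\xi)}P(\xi)\widehat F(\tau,\xi)\xi\,d\tau .
\]
Since $|\widehat F(\tau,\xi)|\leq CA\n{w(\tau)}_{L^2}$, it follows that
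\[
\sup_{t\leq T_1}\n{w(t)}_{L^2}\leq CA\Bigl(\int|\xi|^2\min\{T_1^2,m(\xi)^{-2}\}\,d\mu\Bigr)^{1/2}\sup_{t\leq T_1}\n{w(t)}_{L^2}.
\]
By \eqref{eq:int} and dominated convergence, the integral tends to zero as $T_1\to0$. Hence $w=0$ on $[0,T_1]$, where $T_1>0$ depends only on $A$, $n$, and $m$. Finitely many repetitions cover $[0,T]$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:2} and \ref{thm:3}}
\begin{proof}[Proof of Theorem \ref{thm:2} and Theorem \ref{thm:3}\,(2)]
Assume $I_g=\infty$; this includes $g\equiv1$. The stationary solution on $\T^n$ was obtained in the proof of Theorem \ref{thm:1}\,(1).

Take $V$ from Proposition \ref{prop:V}, with $N$ so large that $C\delta_N\leq\varepsilon_1$ in \eqref{eq:V2}. By Remark \ref{rem:V}\,(1), every translate $V(\cdot-y)$ satisfies the hypotheses of Proposition \ref{prop:evol}. We obtain global weak solutions
\[
u^y=V(\cdot-y)+w^y,\qquad u^y(0)=u_0,
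\]
with $w^y(t)\in H^1$ for almost every $t$. Let $y\neq y'$. By Remark \ref{rem:V}\,(2), near $y$ the field $V(\cdot-y')$ is in $H^1$, while $V(\cdot-y)$ is not. Hence $u^y(t)-u^{y'}(t)\notin H^1$ for almost every $t$, and in particular $u^y(t)\neq u^{y'}(t)$. The strong continuity and the exponential convergence follow from Proposition \ref{prop:evol}\,(1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}\,(1)]
Since $|\xi|^2m(\xi)^{-2}=|\xi|^{-n}g(\xi)^{-2}$, the assumption $I_g<\infty$ gives \eqref{eq:int}. Uniqueness follows from Proposition \ref{prop:unique}, and existence from Proposition \ref{prop:evol} with $V=0$.

Let $U$ be a stationary solution on $\T^n$. By uniqueness, it coincides with the solution given by Proposition \ref{prop:evol} for $V=0$ and $u_0=U$. The energy inequality in (3) then forces $\LL^{1/2}U=0$, so $U$ is constant.
\end{proof}

\appendix
\section{A convolution estimate for slow weights}\label{sec:a}
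\begin{lemm}\label{lemm:conv}
Let $p_1,p_2$ be slow, and let $s_1,s_2\leq n-1/4$ satisfy $s_1+s_2\geq n+1/4$. Then, for all $\xi\in\R^n$,
\[
\int\frac{p_1(\xi-\eta)}{\jb{\xi-\eta}^{s_1}}\,\frac{p_2(\eta)}{\jb\eta^{s_2}}\,d\mu(\eta)\leq C\,p_1(\xi)p_2(\xi)\jb\xi^{n-s_1-s_2},
\]
where $C$ depends only on $n$ and on the constants in \eqref{eq:slow} for $p_1$ and $p_2$.
\end{lemm}
\begin{proof}
The integrand changes by at most a constant factor on unit cubes, so it suffices to treat Lebesgue measure. Put $R=\jb\xi$ and $A=p_1(\xi)p_2(\xi)$.

If $|\eta|\geq2R$, then $\jb{\xi-\eta}$ is comparable to $\jb\eta$, and the integrand is at most
\[
CAR^{-1/8}\jb\eta^{-s_1-s_2+1/8}.
\]
Since $s_1+s_2-1/8\geq n+1/8$, this region contributes at most $CAR^{n-s_1-s_2}$.

If $|\eta|<2R$, then at least one of $\jb\eta$ and $\jb{\xi-\eta}$ is at least $R/2$, and both are at most $CR$. Where $\jb{\xi-\eta}\geq R/2$, the integrand is at most
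\[
CAR^{-s_1+1/16}\jb\eta^{-s_2-1/16}.
\]
Since $s_2+1/16\leq n-3/16$, its integral over $\{|\eta|<2R\}$ is at most $CAR^{n-s_1-s_2}$. The region where $\jb\eta\geq R/2$ is treated in the same way, after exchanging $\eta$ and $\xi-\eta$.
\end{proof}

\end{document}
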